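\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\CW}{\mathrm{CW}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{center}
{\LARGE Critical Exponents and Exact Landau Theory for\\[2mm] Long-Range Random Field Ising Models}
\end{center}
\begin{center}
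Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the critical behavior of the random field Ising model on $\Z^d$, $d\ge1$, with couplings proportional to $|x-y|^{-\alpha}$, for $\alpha>d$ close to $d$. For Gaussian fields there is a single critical temperature, the transition is continuous, and the magnetization, susceptibility and specific heat have the classical exponents. For Bernoulli fields there is a tricritical point, where the transition becomes discontinuous. Both results follow from an exact formula: the quenched pressure is the Legendre transform of a $C^n$ function that is $C^n$-close to the Curie--Weiss free energy. The proof is a multiscale analysis in the range of the interaction. The only correlation inequality it uses is FKG.
\end{abstract}

\section{Introduction}

Once a model is known to order, one wants to know how it orders: whether there is one critical temperature, whether the magnetization vanishes continuously there, and with which exponents. For the Ising ferromagnet without disorder, sharpness was proved by Aizenman, Barsky and Fern\'andez \cite{ABF}, and classical exponents for slowly decaying couplings by Aizenman and Fern\'andez \cite{AF}. A random field destroys the tools behind these results, namely the Griffiths and GHS inequalities, random currents and reflection positivity. Even the monotonicity of the magnetization in the temperature is then unknown.

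Rigorous work on the random field Ising model (RFIM) has therefore concentrated on the existence of order. Imry and Ma \cite{IM} predicted that the nearest-neighbor model orders exactly when $d\ge3$. This was confirmed by Imbrie \cite{Imbrie}, Bricmont and Kupiainen \cite{BK}, and Aizenman and Wehr \cite{AW}. Ding and Zhuang \cite{DZ} found a Peierls argument for $d\geq3$. Ding, Liu and Xia \cite{DLX} reached every temperature below the critical temperature of the pure model, for disorder that is small depending on the temperature. Above that temperature there is no order, by Ding, Song and Sun \cite{DSS}.

The long-range RFIM has formal Hamiltonian
\begin{equation}\label{eq:model}
-\frac12\sum_{x\ne y}J_{xy}\sigma_x\sigma_y-\sum_x(H+\eps h_x)\sigma_x,
\qquad J_{xy}=\frac{c_\alpha}{|x-y|^\alpha},
\end{equation}
where $\alpha>d$ and the $h_x$ are i.i.d. We use the Euclidean norm and fix the unit of energy by $\sum_{y\neq0}J_{0y}=1$. At low temperature and weak disorder, Affonso, Bissacot and Maia \cite{ABM} proved order for $d\geq3$ and all $\alpha>d$. Cassandro, Orlandi and Picco \cite{COP} had treated part of the one-dimensional range, and Ding, Huang and Maia \cite{DHM} completed the picture for $d=1,2$. None of these results describes the transition itself at a fixed $\eps>0$.

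The transition is understood on the complete graph. There it is continuous for Gaussian fields \cite{SP}, while Bernoulli fields produce a tricritical point \cite{Aharony}; see \cite{SW} for proofs. For \eqref{eq:model}, renormalization group calculations predict classical critical exponents when $\alpha<4d/3$, the analogue of $d>6$ for short-range couplings \cite{Grinstein,Bray}; see \cite{DH} for numerics. We prove this prediction for the thermodynamic exponents when $\alpha$ is close to $d$. To our knowledge, sharpness, continuity and critical exponents were not previously known for the ordering transition of any RFIM on $\Z^d$ with fixed nonzero disorder.

Write $\theta=(\beta,\eps)$. Let $p(H,\theta)$ be the quenched pressure, normalized as in Section \ref{sec:model}. Let $\mu^\pm$ be the plus and minus Gibbs measures, $m^+=\E\,\mu^+(\sigma_0)$, and $m^*=m^+|_{H=0}$. The susceptibility $\chi$ is the right derivative of $m^+$ at $H=0$.

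\begin{theorem}\label{thm:gauss}
Let $d\ge1$, let $h_0$ be standard Gaussian and let $0<\eps<\sqrt{2/\pi}$. For every $\alpha>d$ close enough to $d$ there are $\beta_c,a,b\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] At $H=0$, the Gibbs measure is almost surely unique for every $\beta\le\beta_c$, and $\mu^+\ne\mu^-$ almost surely for every $\beta>\beta_c$.
\item[(ii)] As $\beta\to\beta_c$ and $H\downarrow0$,
\[
H=(a+o(1))(\beta_c-\beta)\,m^++(b+o(1))(m^+)^3 .
\]
In particular, $m^+\sim(H/b)^{1/3}$ at $\beta_c$.
\item[(iii)] As $\beta\downarrow\beta_c$, $m^*\sim\sqrt{a(\beta-\beta_c)/b}$ and $\chi^{-1}\sim2a(\beta-\beta_c)$. As $\beta\uparrow\beta_c$, $\chi^{-1}\sim a(\beta_c-\beta)$. The function $\partial_\beta^2p(0,\theta)$ has finite one-sided limits at $\beta_c$ and jumps there by $a^2/2b$.
\end{enumerate}
\end{theorem}

The disorder need not be weak: $\eps<\sqrt{2/\pi}$ is the whole range in which the model on the complete graph orders.

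\begin{theorem}\label{thm:bern}
Let $d\ge1$ and let $h_0=\pm1$ with equal probability. For every $\alpha>d$ close enough to $d$ there are a point $\theta_t$ and $C^1$ coordinates $(\tau,w)$ on a neighborhood of $\theta_t$, centered at $\theta_t$, with the following properties.
\begin{enumerate}
\item[(i)] For fixed $w>0$, $m^*>0$ if and only if $\tau<0$, and $m^*\asymp|\tau|^{1/2}$ as $\tau\uparrow0$.
\item[(ii)] For $w=0$, $m^*>0$ if and only if $\tau<0$, and $m^*\asymp|\tau|^{1/4}$ as $\tau\uparrow0$. At $\theta_t$, $m^+\asymp H^{1/5}$ as $H\downarrow0$.
\item[(iii)] For fixed $w<0$, the transition is discontinuous. As $\tau$ varies, $m^*$ takes the value $0$ and positive values, but no value in $(0,c|w|^{1/2})$, where $c>0$ is a constant.
\end{enumerate}
\end{theorem}

Both theorems come from one formula, which needs no symmetry. Define
\[
p_{\rm free}(K,\theta)=\frac1\beta\E\log2\cosh\beta(K+\eps h_0),\qquad
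V_\CW(m,\theta)=\sup_K\{Km-p_{\rm free}(K,\theta)\}-\frac{m^2}2,
\]
and $\Theta_R=[1/R,R]\times[-R,R]$.

\begin{theorem}\label{thm:landau}
Let $d\ge1$, and let $h_0$ be standard Gaussian or have any law on $[-1,1]$. For each $R\ge2$ there is $\bar m\in(0,1)$ such that the following holds for all $n\ge2$ and $\kappa\in(0,1)$. If $\alpha>d$ is close enough to $d$, there is $V\in C^n([-\bar m,\bar m]\times\Theta_R)$ with $\|V-V_\CW\|_{C^n}\le\kappa$ and
\begin{equation}\label{eq:landau}
p(H,\theta)=\max_{|m|\le\bar m}\{Hm-V(m,\theta)\}\qquad\text{for all }|H|\le R,\ \theta\in\Theta_R .
\end{equation}
All maximizers are interior. If $h_0$ is symmetric, $V$ is even in $m$.
\end{theorem}

Convergence of the pressure to its Curie--Weiss value as $\alpha\downarrow d$ is a statement of Lebowitz--Penrose type \cite{LP}. It says nothing about the singularities at a fixed $\alpha$. Theorem \ref{thm:landau} is an identity at fixed $\alpha$, with control of derivatives. It holds at critical points and on coexistence curves.

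\medskip
\textit{Ideas of the proof:} Cut the interaction at range $r$ and replace the rest, of total strength $j_r\asymp r^{d-\alpha}$, by a mean field. FKG and convexity show that this changes the pressure by $O(r^{-1/4})$, at every point of the phase diagram. The mean field solves a variational problem. Its second order condition bounds the susceptibility of the truncated model by about $1/j_r$. The couplings between two ranges $\ell<L$ have strength $j_\ell-j_L$, so adding them is a contraction with ratio about $1-j_L/j_\ell$, even when the full model is critical. The gap is only a tiny negative power of $L$ when $\alpha$ is close to $d$.

We use this contraction, through a Langevin equation for the Hubbard--Stratonovich field, to bound the derivatives of the range-$L$ pressure by a small power of $L$. The disorder creates regions where the contraction fails. With high probability only boundedly many of them occur at each step, and they cost a fixed power of $\ell$, which is harmless when $L$ is a large power of $\ell$. Finally, interpolation between the error $r^{-1/4}$ and the derivative bounds shows that the free energies at successive scales converge in $C^n$.

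Several ingredients have antecedents. Increasing a cutoff in the interaction is central to Hutchcroft's work on long-range percolation \cite{Hutch}. Chatterjee \cite{Chat} combined FKG and convexity to obtain self-averaging in the RFIM. Tolerating finitely many bad boxes is the scheme of multiscale analysis \cite{FS,vDK}, and smoothness in the presence of bad regions, far from the transition, was proved in \cite{vDKP}. Lemma \ref{lem:local} is a variant of a known finite-size criterion, see \cite{AP}. Linearizing a Langevin dynamics is the idea behind \cite{HS,FSp}.

Section 2 sets up the decomposition by scales and compares the truncated pressures. Section 3 contains the multiscale analysis. The three theorems are proved in Section 4.

\section{Preliminaries}

\subsection{The model}\label{sec:model}

Put $s=\alpha-d$. Let $\|\cdot\|$ be the supremum norm, $\Lambda(x,\rho)=\{y\in\Z^d:\|y-x\|\le\rho\}$ and $\Lambda(\rho)=\Lambda(0,\rho)$. Distances between sites refer to this norm, except in $J_{xy}$ and in the balls defined below. Real numbers are identified with constant vectors. For a finite set $B$, let $M_B=|B|^{-1}\sum_{x\in B}\sigma_x$.

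For a finite system with partition function $Z$, write $F=\beta^{-1}\log Z$ and let $\av\cdot$ be the Gibbs average. The symbols $\PP$ and $\E$ refer to $h$. The pressure $p$ is the limit of $\E F/|\Lambda|$ along boxes. It is convex and $1$-Lipschitz in $H$.

All systems below have nonnegative couplings. By FKG, their Gibbs measures increase with the field and the boundary condition. Thus the average of an increasing function of the spins in a subvolume lies between its averages in that subvolume with minus and plus boundary conditions. We call these facts \emph{monotonicity}. They imply the standard identity
\begin{equation}\label{eq:onesided}
\E\,\mu^\pm(\sigma_0)=\partial_H^\pm p .
\end{equation}
Indeed, $\E\mu^+(\sigma_0)$ is the limit of the derivatives of the finite-volume plus pressures, so it is a subgradient of $p$. It is right-continuous in $H$, as a decreasing limit of continuous increasing functions. The Gibbs measure is almost surely unique if the two derivatives agree. Otherwise $\mu^+\ne\mu^-$ almost surely, by ergodicity; see \cite[Chapter 7]{Bovier}.

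Derivatives of $\av{\sigma_x}$ in the field are cumulants. Hence, in a system with $v$ free spins,
\begin{equation}\label{eq:crude}
|D^i\av{\sigma_x}[w_1,\dots,w_i]|\le C_iv^i\qquad\text{if }\|w_1\|,\dots,\|w_i\|\le1 .
\end{equation}

We fix $d$, the law of $h_0$, $R$ and $n$, and take $\theta\in\Theta_{2R}$. The scales are
\[
L_{k+1}=L_k^{4/3},\qquad k\geq0.
\]
Parameters are chosen in this order: a small $\eta\le1/300$, a large integer $q$, a large $N$, a large $L_0$, and last a small $s$. All statements are understood in this sense. Constants $C,c$ never depend on $k$, $L_0$ or $s$.

\subsection{Decomposition of the interaction}

For $z\in\R^d$ and $t\ge1$, call $B=\{x\in\Z^d:|x-z|<t/2\}$ a \emph{ball of scale $t$}. Give the balls the measure $d\pi=a_\alpha t^{-\alpha-d-1}dz\,dt$. Let $\omega(v)$ be the volume of the intersection of two Euclidean balls of diameter $1$ with centers at distance $v$. For $x\ne y$,
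\[
\int\one_{\{x,y\in B\}}d\pi=a_\alpha\int_1^\infty t^{-\alpha-1}\omega(|x-y|/t)\,dt=\frac{a_\alpha}{|x-y|^\alpha}\int_0^1v^{\alpha-1}\omega(v)\,dv .
\]
This equals $J_{xy}$ for a suitable $a_\alpha\asymp s$. We use the left side to define also $J_{xx}=O(s)$, and include the diagonal in the Hamiltonian. This changes $p$ and $V$ by a constant of order $s$, so it does not affect the theorems.

For a family $\mathcal F$ of balls, put $W^{\mathcal F}_{xy}=\int_{\mathcal F}\one_{\{x,y\in B\}}d\pi$. This matrix is positive semidefinite and has nonnegative entries. The \emph{$r$-system} has couplings $J^r$ given by all balls of scale at most $r$. Its range is at most $r$. Let $p_r(K)$ be its pressure in the field $K+\eps h$, and $p_\infty=p$. The pressure in a cube or torus of side $\rho$ differs from $p_r$ by at most $Cr/\rho$. The symbol $p_r'$ denotes any subgradient.

Let $j_r=\sum_y(J-J^r)_{0y}$ and $j_\infty=0$. Since $\sum_y\omega(|y|/t)\asymp t^d$,
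\begin{equation}\label{eq:j}
cr^{-s}\le j_r\le\min\{2,Cr^{-s}\}.
\end{equation}
Moreover, for fixed $r$, $\sum_yJ^r_{0y}\to0$ and $j_r\to1$ as $s\downarrow0$.

\subsection{Comparison of scales}

We first show that block magnetizations concentrate for most values of the uniform field.

\begin{lemma}\label{lem:var}
Consider the $r$-system on a torus $\T$ of side larger than $4r$, in the field $K+\eps h$. Put $m(K)=\E\av{\sigma_0}$. For every nonempty $B\subset\T$,
\[
\int_\R\E\av{(M_B-m(K))^2}\,dK\le C|B|^{-1/2}.
\]
\end{lemma}

\begin{proof}
By FKG, $\beta|B|^2(\av{M_B^2}-\av{M_B}^2)\le\sum_{x\in B}\partial_K\av{\sigma_x}$. So the thermal variance has integral at most $2/(\beta|B|)$.

Let $X(v)$ be the change of $F$ when $v\one_B$ is added to the field. For $v>0$, convexity gives $-X(-v)\le v|B|\av{M_B}\le X(v)$. Monotonicity gives $\E X(v)\le v|B|m(K+v)$ and $-\E X(-v)\ge v|B|m(K-v)$. Therefore
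\begin{equation}\label{eq:sand}
|\av{M_B}-m(K)|\le m(K+v)-m(K-v)+\sum_\pm\frac{|X(\pm v)-\E X(\pm v)|}{v|B|}.
\end{equation}
Let $\Delta_z\in[0,2]$ be the change of $\av{\sigma_z}$ caused by $v\one_B$, so that $\partial_{h_z}X(v)=\eps\Delta_z$. We claim that $\Var X(v)\le C\sum_z\E\Delta_z^2$. For Gaussian fields this is the Poincar\'e inequality. For bounded fields it follows from the Efron--Stein inequality. Indeed, $\Delta_z=\tanh(\beta\eps h_z+b_1)-\tanh(\beta\eps h_z+b_2)$ with $b_1,b_2$ independent of $h_z$, so changing $h_z$ multiplies $\Delta_z$ by at most $e^{4\beta|\eps|}$.

Now $\sum_z\Delta_z=\partial_KX(v)$, and $X(v)\to\pm v|B|$ as $K\to\pm\infty$. Thus $\int\Var X(v)\,dK\le Cv|B|$, and likewise for $-v$. Also $\int(m(K+v)-m(K-v))^2dK\le8v$. Square \eqref{eq:sand}, integrate, and take $v=|B|^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop:LP}
Let $L_0\le r<r'<\infty$ and $j=j_r-j_{r'}$. Let $p^\T_r,p^\T_{r'}$ be the pressures on a torus of side larger than $4r'$. For all $K,\mu\in\R$,
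\begin{equation}\label{eq:lower}
p^\T_{r'}(K)\ge p^\T_r(K+j\mu)-j\mu^2/2 .
\end{equation}
For each $K$ there is $K'$ with $|K'-K|\le r^{-1/4}$ such that, with $m'=(p^\T_{r'})'(K')$,
\begin{equation}\label{eq:upper}
p^\T_r(K'')\ge p^\T_{r'}(K')+(K''-K')m'-j(m')^2/2-Cr^{-1/4}\qquad\text{for all }K''.
\end{equation}
Consequently, also for $r'=\infty$,
\begin{equation}\label{eq:LP}
0\le p_{r'}(K)-\max_{\mu\in\R}\{p_r(K+j\mu)-j\mu^2/2\}\le Cr^{-1/4},
\end{equation}
and the maximum is attained in $[-1,1]$.
\end{proposition}

\begin{proof}
Put $W=J^{r'}-J^r$. Inequality \eqref{eq:lower} follows from $(\sigma-\mu)\cdot W(\sigma-\mu)\ge0$. In the $r'$-system at field $K'$,
\[
\frac{\E\av{\sigma\cdot W\sigma}}{|\T|}=j\,m(K')^2+\frac1{|\T|}\int|B|^2\,\E\av{(M_B-m(K'))^2}\,d\pi,
\]
where the integral is over the balls of the torus with scale in $(r,r']$. These have $|B|\ge cr$, and $|\T|^{-1}\int|B|^2d\pi=j$. By Lemma \ref{lem:var}, the last term has $K'$-integral at most $Cr^{-1/2}$. So it is at most $Cr^{-1/4}$ for some $K'$ within $r^{-1/4}$ of $K$. Jensen's inequality for the ratio of the two partition functions gives \eqref{eq:upper}.

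For \eqref{eq:LP}, take $K''=K'+jm'$ and use that pressures are $1$-Lipschitz. Then let the torus grow and, if needed, let $r'\to\infty$. The Lipschitz bound also puts the maximizer in $[-1,1]$.
\end{proof}

Given $(H,m,\theta)$, define the \emph{effective field} and the \emph{defect} at scale $r$ by
\[
K_r=H+j_rm,\qquad \mathcal D_r(H,m,\theta)=p(H)-p_r(K_r)+j_rm^2/2 .
\]
By \eqref{eq:LP}, $\mathcal D_r$ is nonnegative and nonincreasing in $r$, and $\min_{|m|\le1}\mathcal D_r\le Cr^{-1/4}$. It is Lipschitz in $(H,m,\theta)$ for bounded $m$, uniformly in $r$. The inequality $\mathcal D_r(H,m+v/j_r,\theta)\ge0$ reads
\begin{equation}\label{eq:quad}
\varphi_r(v):=p_r(K_r+v)-p_r(K_r)-mv\le\frac{v^2}{2j_r}+\mathcal D_r(H,m,\theta)\qquad(v\in\R).
\end{equation}
By convexity, $v\varphi_r'(v)\le\varphi_r(2v)-\varphi_r(v)\le\varphi_r(2v)+\varphi_r(-v)$. Hence
\begin{equation}\label{eq:slope}
|p_r'(K_r+w)-m|\le Cv/j_r\qquad\text{if }v>0,\ |w|\le v,\ \mathcal D_r\le v^2 .
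\end{equation}

\begin{lemma}\label{lem:nest}
Let $10\eta\le a\le1/7$. If $\mathcal D_{L_{k+1}}(H,m,\theta)\le L_{k+1}^{-a}$, then $\mathcal D_{L_k}(H,m,\theta)\le L_k^{-a}$.
\end{lemma}

\begin{proof}
Put $r=L_k$, $r'=L_{k+1}$, and omit $H,\theta$. Let $\mu$ attain the maximum in \eqref{eq:LP} at $K=K_{r'}$. Define $\tilde m$ by $j_r\tilde m=j\mu+j_{r'}m$. Then $j\mu^2+j_{r'}m^2-j_r\tilde m^2\ge j_{r'}(\tilde m-m)^2$, so
\[
\mathcal D_r(\tilde m)+j_{r'}(\tilde m-m)^2/2\le \mathcal D_{r'}(m)+Cr^{-1/4}.
\]
The function $x\mapsto\mathcal D_r(x)-j_rx^2/2$ is concave. Apply midpoint concavity at $m$ and $2\tilde m-m$, and use $\mathcal D_r\ge0$. This gives
\[
\mathcal D_r(m)\le2\mathcal D_r(\tilde m)+j_r(\tilde m-m)^2\le\frac{2j_r}{j_{r'}}\big(r^{-4a/3}+Cr^{-1/4}\big).
\]
By \eqref{eq:j}, the right side is at most $r^{-a}$ if $s\le\eta$ and $L_0$ is large.
\end{proof}

\begin{definition}
Let $|m|\le1$. The triple $(H,m,\theta)$ is \emph{$k$-stable} if $|H|\le2R$, $\theta\in\Theta_{2R}$ and $\mathcal D_{L_k}\le L_k^{-10\eta}$. It is \emph{$k$-optimal} if $|H|\le R$, $\theta\in\Theta_R$ and $\mathcal D_{L_k}\le L_k^{-1/7}$.
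\end{definition}

Both properties pass from $k+1$ to $k$. By compactness, for every $(H,\theta)$ there is $m\in[-1,1]$ with
\begin{equation}\label{eq:allk}
\mathcal D_{L_k}(H,m,\theta)\le L_k^{-1/7}\qquad\text{for all }k .
\end{equation}
For Gaussian fields, the constants in Lemma \ref{lem:var}, Proposition \ref{prop:LP} and Lemma \ref{lem:nest} need no upper bound on $\beta$. In that case \eqref{eq:slope} and \eqref{eq:allk} hold for all $\beta\ge1$.

\section{Multiscale analysis}

Let $P_k(K,\theta)$ be the pressure of the $L_k$-system on the torus of side $\lceil L_k^3\rceil$. It is smooth, and $|P_k-p_{L_k}|\le CL_k^{-2}$. This section proves the following bound.

\begin{proposition}\label{prop:smooth}
There is $C_1$, depending only on $n$, such that for every $k$-stable triple all derivatives of $P_k$ of orders $1,\dots,n+1$ at $(K_{L_k},\theta)$ are bounded by $L_k^{C_1\eta}$.
\end{proposition}

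\subsection{Good sites and bad events}

Put $\bar n=2n+2$, $A=(4/3)^q$, and take $N\ge\max\{6dA,\,4d(\bar n+2)^2\}$. For a function $f$ of finitely many field variables, let
\[
[f]_\delta=\max_{0\le i\le\bar n}\ \sup_{\|u\|\le\delta}\ \sup_{\|w_1\|,\dots,\|w_i\|\le1}|D^if(u)[w_1,\dots,w_i]| .
\]
Fix $(H,m,\theta)$. Let $f^\pm_{x,r,\rho}(u)$ be the mean of $\sigma_x$ in the $r$-system in $\Lambda(x,\rho)$, with boundary condition $\pm$ and field $K_r+\eps h+u$. Put
\[
\delta_r=r^{-3\eta},\qquad G_{r,\rho}(x)=\sup_{\|u\|\le\delta_r}\big(f^+_{x,r,\rho}(u)-f^-_{x,r,\rho}(u)\big).
\]

\begin{definition}
A site $x$ is \emph{$r$-good} if $G_{r,r^2}(x)\le r^{-N}$ and $[f^+_{x,r,r^2}]_{\delta_r}\le r^\eta$. Otherwise it is \emph{$r$-bad}.
\end{definition}

This property depends only on $h$ in $\Lambda(x,r^2)$.

\begin{proposition}\label{prop:msa}
For every $k$-stable triple, $\PP(0\text{ is $L_k$-bad})\le L_k^{-N}$.
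\end{proposition}

We start with two tools. The first turns an accurate approximation into a bound on derivatives.

\begin{lemma}\label{lem:transfer}
Let $r\ge L_0$ and $\delta\ge1/r$. Let $f(u)$ be the mean of a spin in a system with at most $r^{4d}$ free spins and additional field $u$. If $|f(u)-\hat f(u)|\le r^{-N}$ for $\|u\|\le\delta$, then $[f]_{\delta/2}\le[\hat f]_\delta+1$.
\end{lemma}

\begin{proof}
Take mixed difference quotients of order $i\le\bar n$ with step $t=r^{-4d(\bar n+2)}$. By \eqref{eq:crude}, that of $f$ is within $Ctr^{4d(\bar n+1)}\leq1/2$ of the derivative of $f$. It is also within $2^it^{-i}r^{-N}\le1/2$ of the difference quotient of $\hat f$, which is bounded by $[\hat f]_\delta$.
\end{proof}

\begin{lemma}\label{lem:local}
If $r\geq L_0$ and $\PP(0\text{ is $r$-bad})\le r^{-N}$, then $\E G_{r,r^3}(0)\le e^{-\sqrt r/2}$.
\end{lemma}

\begin{proof}
Let $\rho\ge r$ and $S=\Lambda(3\rho)\setminus\Lambda(2\rho)$. For fixed $u$, couple the plus and minus measures in $\Lambda(4\rho)$ monotonically. The conditional mean of $\sigma_0$, given the spins outside $\Lambda(2\rho)$, depends only on the spins in $S$. Its oscillation is at most $G_{r,\rho}(0)$. The two configurations differ at $y\in S$ with probability at most $G_{r,\rho}(y)$. Hence
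\[
G_{r,4\rho}(0)\le G_{r,\rho}(0)\sum_{y\in S}G_{r,\rho}(y).
\]
The two factors are independent. So $g(\rho)=(28\rho)^d\,\E G_{r,\rho}(0)$ satisfies $g(4\rho)\le g(\rho)^2$. Also $g(r^2)\le3(28r^2)^dr^{-N}\le1/e$. Iterate $\lfloor\log_4r\rfloor$ times, and use that $G_{r,\rho}$ decreases in $\rho$.
\end{proof}

We prove Proposition \ref{prop:msa} by induction, in steps of $q$. For $k<q$, the boxes involved are fixed before $s$ is chosen. As $s\downarrow0$, the couplings in these boxes vanish. So $f^\pm_{0,L_k,L_k^2}(u)$ converges to $\tanh\beta(H+m+\eps h_0+u_0)$ with its first $\bar n$ derivatives, uniformly in $h$, $u$ and the triple. For $L_0$ large and $s$ small, every site is therefore good.

For the induction step, fix a $(k+q)$-stable triple and put
\[
\ell=L_k,\qquad L=L_{k+q}=\ell^A .
\]
By Lemma \ref{lem:nest}, $\mathcal D_r\le\ell^{-10\eta}$ for $r\in\{L_k,\dots,L_{k+q}\}$, and the induction hypothesis applies at scale $\ell$. We will choose $A\geq8$. We use the quantities
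\[
\lambda=\ell^{-1/30},\quad v_0=\ell^{-5\eta},\quad v_1=\ell^{-4\eta},\quad\delta=\ell^{-3\eta},\quad\gamma=\ell^{-\eta},\quad\Gamma=\ell^{\eta/10}.
\]
Note that $\lambda\le\ell^{-10\eta}$. We require $s\le\eta/(20qA)$. Then, by \eqref{eq:j}, for any fixed $C$ and large $L_0$,
\begin{equation}\label{eq:Gamma}
(C/j_L)^q\le\Gamma .
\end{equation}
A quantity is \emph{negligible} if it is at most $\exp(-\ell^c)$ for some constant $c>0$. Multiplication by a fixed power of $L$ preserves this property.

Let $\cE_1$ be the event that $G_{\ell,\ell^3}(y)\le\exp(-\ell^{1/3})$ for all $y\in\Lambda(L^2)$. By Lemma \ref{lem:local}, $\PP(\cE_1^c)$ is negligible.

Let $\cE_2$ be the event that the $\ell$-bad sites of $\Lambda(L^2)$ can be covered by $\lceil4A\rceil$ boxes of radius $2\ell^2$. If it fails, there are $\lceil4A\rceil$ bad sites at mutual distances larger than $2\ell^2$. By independence,
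\begin{equation}\label{eq:E2}
\PP(\cE_2^c)\le\big((3L^2)^d\ell^{-N}\big)^{\lceil4A\rceil}\le L^{-2N}.
\end{equation}

\subsection{Block magnetizations}

The next lemma defines a third event. It does not use stability.

\begin{lemma}\label{lem:block}
There is an event $\cE_3$, with $\PP(\cE_3^c)$ negligible, on which the following holds. Let $r\in\{L_k,\dots,L_{k+q}\}$ and $|K|\le4R$. Consider the $r$-system in a volume contained in $\Lambda(L^2)$, with any boundary condition. Suppose that its field is at most $K+\eps h$ on a subset $S$ of the volume. Then, except with negligible Gibbs probability,
\[
M_B\le p_r'(K+3\lambda)+4\lambda
\]
simultaneously for all balls $B$ of scale at least $r^{3/4}$ whose $2r^{7/6}$-neighborhood lies in $S$. If the field is at least $K+\eps h$ on $S$, the same holds for the inequality $M_B\ge p_r'(K-3\lambda)-4\lambda$.
\end{lemma}

\begin{proof}
We prove the upper bound; the lower bound is symmetric. Fix $r$ and $K$, and put $t=r^{-1/30}\le\lambda$. In a cube of side $\lceil r^{7/6}\rceil$ with plus boundary condition, the pressure is within $Cr^{-1/6}$ of $p_r$. By convexity, its derivative at $K+t$ is at most
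\[
p_r'(K+2t)+Cr^{-1/6}/t\le m_1:=p_r'(K+2t)+t .
\]
So $\E\av{\sigma_x}\le m_1$ at some site $x$ of this cube.

Let $Q$ be a cube of side $\lceil r^{2/3}\rceil$ and let $Q^*$ be its $2r^{7/6}$-neighborhood. For $y\in Q$, translate the first cube so that $x$ lands on $y$. The translate lies in $Q^*$. By monotonicity, $\E\av{\sigma_y}\le m_1$ in $Q^*$ with plus boundary condition and field $K+t+\eps h$.

Now consider $Q^*$ with plus boundary condition and field $K+\eps h$. Let $X$ be the change of $F$ when $t\one_Q$ is added to the field. Then $\E X\le t|Q|m_1$. The variable $X$ is $2|\eps|$-Lipschitz in each $h_y$, $y\in Q^*$. Gaussian concentration, or the bounded differences inequality, gives
\[
\PP\big(X>t|Q|(m_1+t)\big)\le\exp(-ct^4|Q|^2/|Q^*|)\le\exp(-cr^{1/30}).
\]
Outside this event, Markov's inequality for $e^{\beta t|Q|M_Q}$ bounds the Gibbs probability of $M_Q>m_1+2t$ by $\exp(-\beta t^2|Q|)$. By monotonicity, the bound persists in any larger volume whose field is at most $K+\eps h$ on $Q^*$.

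Let $\cE_3$ require this, and its symmetric version, for all $r$, all such $Q\subset\Lambda(L^2)$ and all $K\in\lambda\Z\cap[-5R,5R]$. A general $K$ is rounded up to this grid. Finally, a ball of scale at least $r^{3/4}$ is filled by disjoint cubes $Q$, up to a fraction $Cr^{-1/12}\le\lambda/2$ of its sites.
\end{proof}

From now on $h\in\cE_1\cap\cE_2\cap\cE_3$ is fixed. By $\cE_2$ we can choose $\rho\in[L^2/2,L^2]$ such that, with
\[
\Lambda=\Lambda(\rho),\qquad\Lambda_i=\Lambda(\rho-iL^{3/2}),
\]
all $\ell$-bad sites of $\Lambda$ lie in $\Lambda_5$. We freeze the spins outside $\Lambda$, all to $+1$ or all to $-1$.

Let $\cB$ be the family of balls of scale in $(\ell,L]$ that meet $\Lambda$. Let $\cR\subset\cB$ consist of those of scale at most $\ell^7$ that contain a bad site of $\Lambda$. Their union $U$ satisfies
\begin{equation}\label{eq:U}
U\subset\Lambda_4,\qquad|U|\le\ell^{8d}.
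\end{equation}
For $\mathcal F\subset\cB$, let $\mu^{\mathcal F}_u$ be the Gibbs measure of the $\ell$-system in $\Lambda$ with field $K_\ell+\eps h+u$, reweighted by
\[
\exp\big(\tfrac\beta2(\sigma-m)\cdot W^{\mathcal F}(\sigma-m)\big).
\]
This is again a ferromagnet. If $\mathcal F$ consists of all balls in $\cB$ of scale at most $r$, it is the $r$-system with field $K_r+\eps h+u$. In particular, $\mu^\cB_u(\sigma_0)=f^\pm_{0,L,\rho}(u)$.

We use the Hubbard--Stratonovich transformation in the following form. Let $\mathcal F'\subset\mathcal F$ and $W=W^{\mathcal F'}$. Then
\[
e^{\frac\beta2(\sigma-m)\cdot W(\sigma-m)}=\int e^{\beta\zeta\cdot(\sigma-m)}\,\mathcal N(0,W/\beta)(d\zeta).
\]
This defines a joint law of $(\sigma,\zeta)$ in which $\sigma$ has law $\mu_u^{\mathcal F}$. Given $\zeta$, the law of $\sigma$ is $\mu^{\mathcal F\setminus\mathcal F'}_{u+\zeta}$. Given $\sigma$, the field $\zeta$ is Gaussian with mean $W(\sigma-m)$ and covariance $W/\beta$. We call $\zeta$ the \emph{auxiliary field of $\mathcal F'$}. Since $W_{xx}\le C\ell^{-d}$, except with negligible probability
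\begin{equation}\label{eq:zeta}
\Big|\zeta_x-\int_{\mathcal F'}\one_{\{x\in B\}}|B|(M_B-m)\,d\pi\Big|\le\lambda\qquad\text{for all }x .
\end{equation}
The measure $\one_{\{x\in B\}}|B|\,d\pi$ has mass at most $j_\ell-j_L\le2$ on $\cB$.

\begin{lemma}\label{lem:apriori}
Let $v_0\le v\le v_1$ and $\|u\|\le v$. Under both $\mu_u^\cB$ and $\mu_u^{\cB\setminus\cR}$, except with negligible probability,
\[
|M_B-m|\le4\Gamma^2v\qquad\text{for all }B\in\cB\text{ contained in }\Lambda_1 .
\]
\end{lemma}

\begin{proof}
We first treat $\mu_u^\cB$ and prove the better bound $\Gamma v$, for all $v\in[v_0,\delta]$. We descend through the scales $r=L_{k+q},\dots,L_{k+1}$. Suppose that, except with negligible probability, $|M_B-m|\le w$ for all balls of scale in $(r,L]$ inside $\Lambda(\rho')$, where $w\geq v$. For $r=L$ this is vacuous, with $w=v$ and $\rho'=\rho$.

Introduce the auxiliary field of the balls of scale in $(r,L]$. By \eqref{eq:zeta}, $|u+\zeta|\le4w$ on $\Lambda(\rho'-L)$, except with negligible probability. Given $\zeta$, the spins form an $r$-system with field $K_r+\eps h+u+\zeta$. Lemma \ref{lem:block} and \eqref{eq:slope} give $|M_B-m|\le Cw/j_L$ for the balls of scale in $(r^{3/4},r]$ inside $\Lambda(\rho'-3L^{7/6})$. This is the hypothesis at the next scale down. After $q$ steps the claim follows from \eqref{eq:Gamma} and $3qL^{7/6}\le L^{3/2}$.

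For $\mu_u^{\cB\setminus\cR}$, put $w=v+3\Gamma v_0\le\delta$. Under $\mu^\cB_w$, let $\zeta$ be the auxiliary field of $\cR$. The measure $\mu^\cB_w$ dominates $\mu_0^\cB$. So the first part and \eqref{eq:zeta} show that $\zeta\ge-3\Gamma v_0$ everywhere with probability at least $1/2$. On this event $w+\zeta\ge u$. Hence, for every increasing event $I$,
\[
\mu_u^{\cB\setminus\cR}(I)\le2\mu_w^\cB(I).
\]
Take for $I$ the event that $M_B>m+\Gamma w$ for some $B\in\cB$ inside $\Lambda_1$. The right side is negligible by the first part, and $\Gamma w\le4\Gamma^2v$. The lower bound is symmetric.
\end{proof}

\subsection{Contraction}

Write $f_y=f^+_{y,\ell,\ell^3}$, and define the local susceptibility
\[
\chi_y=\sup_{\|w\|\le\delta/2}\sum_z\partial_zf_y(w).
\]
All terms of the sum are nonnegative. By \eqref{eq:crude}, $\chi_y\le C\ell^{3d}$ and $[f_y]_\delta\le C\ell^{3d\bar n}$ for every $y$. If $y$ is good, monotonicity and Lemma \ref{lem:transfer} give $[f_y]_{\delta/2}\le2\ell^\eta$. In this subsection $W=W^{\cB\setminus\cR}$.

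\begin{lemma}\label{lem:contr}
For every $x$, $\sum_{y\in\Lambda_2}W_{xy}\chi_y\le1-\gamma$.
\end{lemma}

\begin{proof}
Let $B\in\cB\setminus\cR$ meet $\Lambda_2$, so that $B\subset\Lambda_1$. For constant fields $v$, put $g(v)=|B|^{-1}\sum f_y(v)$, where the sum is over the good sites of $B$. Let $b=\delta/2$ and $0\le v\le b$.

Including the bad sites can only increase $g(v)-g(-v)$. By $\cE_1$, $f_y(\pm v)$ differs negligibly from the mean of $\sigma_y$ in the $\ell$-system in $\Lambda$ with the same field. Thus Lemma \ref{lem:block} gives
\[
g(v)-g(-v)\le\varphi_\ell'(v+3\lambda)-\varphi_\ell'(-v-3\lambda)+9\lambda .
\]
Integrate over $[0,b]$. Using $|g''|\le2\ell^\eta$, $\varphi_\ell(3\lambda)+\varphi_\ell(-3\lambda)\ge0$ and \eqref{eq:quad}, we get
\[
g'(0)b^2-C\ell^\eta b^3\le(b+3\lambda)^2/j_\ell+2\ell^{-10\eta}+9\lambda b .
\]
Hence $g'(0)\le1/j_\ell+C\ell^{-2\eta}$. For good $y$, $\chi_y\le\sum_z\partial_zf_y(0)+\delta\ell^\eta$.

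If $B$ contains a bad site, its scale exceeds $\ell^7$. By $\cE_2$, the bad sites then contribute at most $C\ell^{5d}\le|B|/\ell$ to $\sum_{y\in B}\chi_y$. In all cases,
\[
\sum_{y\in B}\chi_y\le|B|(1/j_\ell+\gamma).
\]
Integrating over the balls that contain $x$ bounds the sum in the statement by
\[
(j_\ell-j_L)(1/j_\ell+\gamma)\le1-j_L/2+2\gamma\le1-\gamma .\qedhere
\]
\end{proof}

Below, $C_*$ denotes exponents that depend only on $d$ and $n$. In particular, they do not depend on $q$. Multiplicative constants are absorbed by taking $L_0$ large.

\begin{lemma}\label{lem:langevin}
For $y\in\Lambda_4$ there is a function $g_y$, the same for both boundary conditions, such that $[g_y]_{v_1}\le\ell^{C_*}$ and $\sup_{\|u\|\le v_1}|\mu_u^{\cB\setminus\cR}(\sigma_y)-g_y(u)|$ is negligible.
\end{lemma}

\begin{proof}
Vectors are indexed by the sites within distance $L$ of $\Lambda$.

\emph{Construction.} Choose a smooth $\vartheta:\R\to[-\delta/2,\delta/2]$ that is the identity on $[-\delta/4,\delta/4]$ and satisfies $0\le\vartheta'\le1$ and $|\vartheta^{(i)}|\le C_i\delta^{1-i}$. Apply it coordinatewise. Put $\hat a_x(w)=f_x(\vartheta(w))$ for $x\in\Lambda_2$, and $\hat a_x=m$ otherwise. Lemma \ref{lem:contr} gives, for all $w,w'$ and $x$,
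\begin{equation}\label{eq:lip}
|(W\hat a(w)-W\hat a(w'))_x|\le(1-\gamma)\max_{\|z-x\|\le2L}|w_z-w'_z| .
\end{equation}
Let $\mathsf B$ be a standard Brownian motion. Define $Y$ and $\hat X$, both started from $0$, by
\[
dY_t=-Y_t\,dt+\sqrt{2/\beta}\,W^{1/2}d\mathsf B_t,\qquad
\frac{d}{dt}\hat X_t=-\hat X_t+W\big(\hat a(u+Y_t+\hat X_t)-m\big).
\]
Write $\mathsf E$ for expectation with $h$ fixed, and set
\[
g_y(u)=\mathsf E\,\hat a_y(u+Y_T+\hat X_T),\qquad T=L .
\]

\emph{Derivatives.} The derivatives of $\hat a$ up to order $\bar n$ are bounded everywhere by $\ell^{C_*}$. Differentiate $\hat X_t$ in $u$, $i$ times, in directions of norm at most one. The result $Z_t$ solves
\[
\dot Z_t=-Z_t+A_tZ_t+S_t,\qquad Z_0=0.
\]
Here $A_t=WD\hat a(u+Y_t+\hat X_t)$ has operator norm at most $1-\gamma$ for $\|\cdot\|$, by \eqref{eq:lip}. The source $S_t$ is a sum of boundedly many terms. Each is $W$ times a derivative of $\hat a$, applied to the directions and to derivatives of $\hat X_t$ of order less than $i$. Thus $\sup_t\|Z_t\|\le\gamma^{-1}\sup_t\|S_t\|$. Since $\gamma^{-1}\leq\ell$, induction on $i$ gives $[g_y]_{v_1}\le\ell^{C_*}$.

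\emph{Comparison.} Fix $\|u\|\le v_1$. Let $a_x(w)=\mu_w^\emptyset(\sigma_x)$. Under $\mu_u^{\cB\setminus\cR}$, let $\zeta$ be the auxiliary field of $\cB\setminus\cR$. Its density with respect to $\mathcal N(0,W/\beta)$ has logarithmic gradient $\beta(a(u+\zeta)-m)$. So its law is stationary for
\[
d\zeta_t=\big[-\zeta_t+W(a(u+\zeta_t)-m)\big]dt+\sqrt{2/\beta}\,W^{1/2}d\mathsf B_t .
\]
Indeed, this is the ordinary Langevin equation for $z$ after the substitution $\zeta=W^{1/2}z$. Run it in stationarity, with the same $\mathsf B$. Then $\mu_u^{\cB\setminus\cR}(\sigma_y)=\mathsf E\,a_y(u+\zeta_T)$. The process $X_t=\zeta_t-Y_t$ solves the equation of $\hat X_t$ with the extra term
\[
\mathsf r_t=W\big(a(u+\zeta_t)-\hat a(u+\zeta_t)\big),\qquad\|\mathsf r_t\|\le4 .
\]
Fix $t$. By Lemma \ref{lem:apriori} and \eqref{eq:zeta}, except with negligible probability,
\[
|u+\zeta_t|\le v_1+8\Gamma^2v_1+\lambda\le\delta/4
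\]
within distance $\ell^3$ of $\Lambda_2$. On this event, monotonicity and $\cE_1$ show that $|a_x-\hat a_x|(u+\zeta_t)$ is negligible for all $x\in\Lambda_2$. So $\mathsf E\max_{x\in\Lambda_3}|\mathsf r_t(x)|$ is negligible.

Introduce the norm $\|w\|_y=\max_xe^{-\gamma\|x-y\|/(8L)}|w_x|$. Its weights are negligible outside $\Lambda_3$, so $\epsilon:=\sup_t\mathsf E\|\mathsf r_t\|_y$ is negligible. By \eqref{eq:lip}, the Lipschitz constant of $W\hat a$ in this norm is at most $(1-\gamma)e^{\gamma/4}\le1-\gamma/2$. Duhamel's formula and Gronwall's lemma give
\[
\mathsf E\|X_T-\hat X_T\|_y\le e^{-\gamma T/2}\,\mathsf E\|\zeta_0\|+2\epsilon/\gamma .
\]
This is negligible, as $\mathsf E\|\zeta_0\|\le C$. The function $\hat a_y$ is $C\ell^{3d}$-Lipschitz for $\|\cdot\|_y$, and $\mathsf E|a_y-\hat a_y|(u+\zeta_T)$ is negligible. The lemma follows.
\end{proof}

\subsubsection*{Proof of Proposition \ref{prop:msa}}

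It remains to restore the balls of $\cR$. Let $\|u\|\le v_0$ and $\nu=\mathcal N(0,W^\cR/\beta)$. Fields sampled from $\nu$ vanish outside $U$. The Hubbard--Stratonovich transformation gives
\[
\mu^\cB_u(\sigma_0)=\frac{\int\mu_{u+\zeta}^{\cB\setminus\cR}(\sigma_0)\,e^{S(u,\zeta)}\nu(d\zeta)}{\int e^{S(u,\zeta)}\nu(d\zeta)},\qquad
S(u,\zeta)=\beta\int_0^1\sum_{y\in U}\zeta_y\big(\mu_{u+t\zeta}^{\cB\setminus\cR}(\sigma_y)-m\big)dt .
\]
Define $\hat f(u)$ by restricting both integrals to $\|\zeta\|\le v_1/2$ and replacing each $\mu_w^{\cB\setminus\cR}(\sigma_y)$ by $g_y(w)$. The restriction changes the ratio negligibly, by Lemma \ref{lem:apriori}, \eqref{eq:zeta} and $8\Gamma^2v_0+\lambda\le v_1/2$. So does the replacement, by Lemma \ref{lem:langevin} and \eqref{eq:U}.

Let $\hat S$ be the new exponent. Its $u$-derivatives up to order $\bar n$ are bounded by $C|U|\ell^{C_*}$. Each derivative of $\hat f$ is a sum of boundedly many joint cumulants of derivatives of $g_0(u+\zeta)$ and $\hat S$. These cumulants are taken under the probability measure proportional to $\one_{\{\|\zeta\|\le v_1/2\}}e^{\hat S}\nu$. Therefore
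\[
[\hat f]_{v_0}\le\ell^{C_*},
\]
with a larger $C_*$ that still depends only on $d$ and $n$. We now fix $q$ so that $A\ge\max\{8,(C_*+1)/\eta\}$.

The function $\hat f$ does not depend on the boundary condition. It approximates both $f^\pm_{0,L,\rho}$, and by monotonicity both $f^\pm_{0,L,L^2}$, with negligible error on $\|u\|\le v_0$. Since $\delta_L\le v_0/2$, we get $G_{L,L^2}(0)\le L^{-N}$. Lemma \ref{lem:transfer} gives $[f^+_{0,L,L^2}]_{\delta_L}\le\ell^{C_*}+1\le L^\eta$. Thus $0$ is $L$-good on $\cE_1\cap\cE_2\cap\cE_3$. By \eqref{eq:E2}, this event has probability at least $1-L^{-N}$. \qed

\subsubsection*{Proof of Proposition \ref{prop:smooth}}

Put $L=L_k$ and let $\T$ be the torus of side $\lceil L^3\rceil$. Regard
\[
Z=\sum_\sigma\exp\big(\tfrac\beta2\sigma\cdot J^L\sigma+\psi\cdot\sigma\big)
\]
as a function of independent variables $\beta$ and $\psi\in\R^\T$, and put $a_x=\partial_{\psi_x}\log Z$. All bounds are taken at $\psi=\beta(K_L+\eps h)$.

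Suppose that all sites are $L$-good and $\|h\|\le L^\eta$. By Proposition \ref{prop:msa}, this fails with probability at most $L^{4d-N}$. Monotonicity and Lemma \ref{lem:transfer} bound the multilinear forms $D_\psi^ia_x$ by $CL^\eta$ for $i\le\bar n$.

Let $\xi$ be a centered Gaussian vector with covariance $J^L$, so that $\mathsf E\|\xi\|^2\le C\log L$. Direct differentiation gives
\[
\partial_\beta\log Z=\frac12\sum_{x,y}J^L_{xy}(\partial_{\psi_y}a_x+a_xa_y),\qquad
\partial_\beta a_x=\frac12\mathsf E\,D_\psi^2a_x[\xi,\xi]+D_\psi a_x[J^La].
\]
Differentiate the second identity and use induction on $l$. This bounds $D_\psi^i\partial_\beta^la_x$ by $L^{C(n)\eta}$ whenever $i+2l\le\bar n$. By the first identity and the chain rule, the derivatives of $F/|\T|$ in $(K,\beta,\eps)$ up to order $n+1$ obey a bound of the same form.

For arbitrary $h$, these derivatives are at most $C(|\T|(1+\|h\|))^{n+1}$. By the Cauchy--Schwarz inequality and the choice of $N$, the exceptional event contributes at most $1$ to their expectations. \qed

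\section{Phase transition}

\subsection{The Landau function}

For $|K|\le4R$ and $\theta\in\Theta_{2R}$ we have $|\av{\sigma_0}|\le\tanh\beta(4R+2+|\eps h_0|)$. Together with FKG, this gives
\begin{equation}\label{eq:convex}
|\partial_KP_k|\le\bar m<1,\qquad\partial_K^2P_k\ge\beta\,\E(1-\av{\sigma_0}^2)\ge c,
\end{equation}
where $\bar m$ depends only on $R$ and the law of $h_0$. Increase $\bar m$ so that also $\pm\partial_mV_\CW(\pm\bar m,\theta)>R+1$ on $\Theta_R$. For $|m|<1$, define
\[
U_k(m,\theta)=\sup_K\{Km-P_k(K,\theta)\},\qquad V_k=U_k-j_{L_k}m^2/2 .
\]
Let $\mathcal A_k$ be the set of $(m,\theta)$ such that $(H,m,\theta)$ is $k$-optimal for some $H$. These compact sets decrease with $k$. Put $t_k=L_k^{-1/(20n)}$. The next lemma fixes the choice of $\eta$.

\begin{lemma}\label{lem:Vk}
Let $\eta$ be small enough, depending only on $n$. Let $(H_0,m_0,\theta_0)$ be $k$-optimal, and let $(m,\theta)$ be within $t_k$ of $(m_0,\theta_0)$. Then $|m|\le\bar m$, and $K=\partial_mU_k(m,\theta)$ satisfies
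\[
|K-H_0-j_{L_k}m|\le L_k^{-10\eta}.
\]
The derivatives of $V_k$ of orders $1,\dots,n+1$ at $(m,\theta)$ are bounded by $t_k^{-1/2}$. So is $\partial_K^2P_k(K',\theta)$ for $|K'-K|\le t_k$.
\end{lemma}

\begin{proof}
Put $j=j_{L_k}$ and $K_0=H_0+jm$. The defect is Lipschitz, so $\mathcal D_{L_k}(H_0,m,\theta)\le Ct_k$. Hence \eqref{eq:quad} holds for $P_k$ with error $Ct_k$. As in \eqref{eq:slope}, $|\partial_KP_k(K_0,\theta)-m|\le C\sqrt{t_k}/j$. By \eqref{eq:convex}, the equation $\partial_KP_k(K,\theta)=m$ has a solution with $|K-K_0|\le C\sqrt{t_k}/j$, and $|m|\le\bar m$.

If $\eta\le1/(600n)$, then $C\sqrt{t_k}/j\le L_k^{-10\eta}$. The Lipschitz bound shows in the same way that $(K'-jm,m,\theta)$ is $k$-stable whenever $|K'-K|\le t_k$. So Proposition \ref{prop:smooth} applies at $(K',\theta)$. Differentiate $\partial_KP_k(K,\theta)=m$ implicitly and use \eqref{eq:convex}. This bounds the derivatives of $U_k$ up to order $n+1$ by $L_k^{C(n)\eta}$. The stated bounds follow for small $\eta$.
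\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:landau}]
\emph{Consecutive scales.} Fix $k$, and put $E_k=V_{k+1}-V_k$ and $t=t_{k+1}$. Note that $t^{-1}\le L_k^{1/30}$ and $t^{n+1}\ge L_k^{-1/5}$. On the $t$-neighborhood of $\mathcal A_{k+1}$, Lemma \ref{lem:Vk} bounds the derivatives of $E_k$ of orders $1,\dots,n+1$ by $2t^{-1/2}$. We claim that
\begin{equation}\label{eq:Ek}
|E_k|\le L_k^{-1/5}\qquad\text{on the $(3t/4)$-neighborhood of }\mathcal A_{k+1}.
\end{equation}
Apply Proposition \ref{prop:LP} with $r=L_k$ and $r'=L_{k+1}$, on the torus defining $P_{k+1}$. There $|p_r^\T-P_k|\le CL_k^{-2}$. Taking $\mu=m$ in \eqref{eq:lower} gives $E_k(m,\theta)\le CL_k^{-2}$.

Next use \eqref{eq:upper} with $K=\partial_mU_{k+1}(m,\theta)$. Optimizing over $K''$ gives $E_k(m',\theta)\ge-CL_k^{-1/4}$. By Lemma \ref{lem:Vk}, $|m'-m|\le t^{-1/2}L_k^{-1/4}\le t/4$. Hence $E_k(m,\theta)\ge-Ct^{-1}L_k^{-1/4}$, which proves \eqref{eq:Ek}.

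Expand $E_k$ to order $n$ on a ball of radius $t/4$, and use the equivalence of norms on polynomials of degree at most $n$. On the $(t/2)$-neighborhood of $\mathcal A_{k+1}$, this bounds the derivatives of $E_k$ of order $i\le n$ by
\[
Ct^{-i}\big(L_k^{-1/5}+t^{n+1}t^{-1/2}\big)\le Ct^{n+1/2-i}.
\]

\emph{Construction of $V$.} Choose a smooth $\phi_k$ with values in $[0,1]$ that equals $1$ on $\mathcal A_{k+1}$, is supported in its $(t/2)$-neighborhood, and has derivatives of order $i$ bounded by $C_it^{-i}$. Then $\|\phi_kE_k\|_{C^n}\le Ct_{k+1}^{1/2}$. On $[-\bar m,\bar m]\times\Theta_R$, set
\[
V=V_0+\sum_{k\ge0}\phi_kE_k .
\]
The series has $C^n$ norm at most $\kappa/2$ if $L_0$ is large. With $L_0$ fixed and $s\downarrow0$, we have $j_{L_0}\to1$ and $P_0\to p_{\rm free}$ with all derivatives, locally uniformly. So $V_0\to V_\CW$ in $C^n$, and $\|V-V_\CW\|_{C^n}\le\kappa$ for small $s$. By the choice of $\bar m$, all maximizers in \eqref{eq:landau} are interior. If $h_0$ is symmetric, each $V_k$ is even and each $\phi_k$ can be taken even.

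\emph{The identity.} Fix $|H|\le R$ and $\theta\in\Theta_R$. Take $m$ as in \eqref{eq:allk}. Then $\phi_k(m,\theta)=1$ for all $k$, so $V(m,\theta)=\lim V_k(m,\theta)$. By Lemma \ref{lem:Vk}, $\partial_mU_k(m,\theta)\to H$. Since $P_k\to p$ uniformly, $V(m,\theta)=Hm-p(H,\theta)$.

It remains to show that $Hm-V(m,\theta)\le p(H,\theta)$ for every $|m|\le\bar m$. Choosing $K=H+j_{L_k}m$ in the definition of $U_k$ gives
\begin{equation}\label{eq:gap}
Hm-V_k(m,\theta)\le p(H,\theta)-\mathcal D_{L_k}(H,m,\theta)+CL_k^{-2}.
\end{equation}
If $\phi_k(m,\theta)=1$ for all $k$, let $k\to\infty$. Otherwise let $k$ be the first index with $\phi_k(m,\theta)\ne1$. Then $(m,\theta)\notin\mathcal A_{k+1}$, so
\[
\mathcal D_{L_k}\ge\mathcal D_{L_{k+1}}>L_{k+1}^{-1/7}=L_k^{-4/21}.
\]
By \eqref{eq:Ek}, $|V-V_k|\le2L_k^{-1/5}$ at $(m,\theta)$. As $4/21<1/5$, inequality \eqref{eq:gap} gives $Hm-V(m,\theta)<p(H,\theta)$.
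\end{proof}

By \eqref{eq:onesided}, for $|H|<R$ the magnetization $m^+$ is the largest maximizer in \eqref{eq:landau}. The Gibbs measure is almost surely unique exactly when the maximizer is unique. From now on, primes on $V$ denote derivatives in $m$, and $g=\partial_Kp_{\rm free}$. Thus $V_\CW'(m)=g^{-1}(m)-m$.

\subsection{Gaussian fields}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Let $\phi$ be the density of $\eps h_0$ and let $y(x)=\beta\cosh^{-2}(\beta x)$, so that $g'=y*\phi$. Both functions are even and strictly decreasing on $(0,\infty)$. Hence, for $K>0$,
\[
g''(K)=\int_0^\infty y'(x)\big(\phi(K-x)-\phi(K+x)\big)dx<0,\qquad g'''(0)=-\int y'\phi'<0 .
\]
Also $g'(0)=\int\cosh^{-2}(x)\phi(x/\beta)\,dx$ has positive $\beta$-derivative, is at most $\beta$, and tends to $2\phi(0)>1$ as $\beta\to\infty$. In that limit $p_{\rm free}(\mu)\to\E|\mu+\eps h_0|$ uniformly, and the limit has second derivative $2\phi(0)$ at $0$. So we can fix $R\ge2$, $\mu_0\in(0,1)$ and $c_0>0$ such that
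\begin{equation}\label{eq:lowT}
g'(0)>1\quad\text{and}\quad p_{\rm free}(\mu_0)-\mu_0^2/2-p_{\rm free}(0)\ge c_0\qquad\text{for all }\beta\ge R .
\end{equation}

\emph{The range $1/R\le\beta\le R$.} The signs above show that $V_\CW'''(m)\ge2cm$ on $[0,\bar m]$, uniformly in $\beta$. They also show that $V_\CW''(0)=1/g'(0)-1$ has negative $\beta$-derivative and changes sign. Apply Theorem \ref{thm:landau} with $n=4$ and small $\kappa$. Since $V$ is even, $V'''(m)\ge cm$ on $[0,\bar m]$. The function $\tau(\beta)=V''(0,\theta)$ has negative derivative and a unique zero $\beta_c\in(1/R,R)$.

For $\beta\le\beta_c$, $V$ is strictly convex, and the Gibbs measure is unique. For $\beta>\beta_c$, $V'$ is strictly convex on $[0,\bar m]$, with $V'(0)=0$, $V''(0)<0$ and $V'(\bar m)>R$. So $V$ has exactly two minimizers $\pm m^*$, with $m^*>0$. In both cases, for $0<H<R$, $m^+$ is the unique positive solution of $V'(m)=H$.

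Put $a=-\partial_\beta\tau(\beta_c)>0$, and let $b>0$ be the value of $V''''(0)/6$ at $\beta_c$. As $(m,\beta)\to(0,\beta_c)$,
\[
V'=\tau m+(b+o(1))m^3,\qquad V''=\tau+(3b+o(1))m^2,\qquad\partial_\beta V'=-(a+o(1))m ,
\]
and $\tau\sim a(\beta_c-\beta)$. The maximizers tend to $0$ as $(\beta,H)\to(\beta_c,0)$. This gives (ii) and the asymptotics of $m^*$ and of $\chi=1/V''(m^*)$. Finally, at $H=0$ and $\beta\ne\beta_c$,
\[
\partial_\beta^2p=-\partial_\beta^2V(m^*)+\frac{(\partial_\beta V'(m^*))^2}{V''(m^*)} .
\]
The first term is continuous. The second vanishes for $\beta<\beta_c$ and tends to $a^2/2b$ as $\beta\downarrow\beta_c$.

\emph{The range $\beta<1/R$.} Dobrushin's uniqueness criterion holds for every field, because $\sum_{y\neq0}\tanh(\beta J_{0y})<1$.

\emph{The range $\beta>R$.} Take $m$ as in \eqref{eq:allk} with $H=0$. By \eqref{eq:lowT}, for small $s$ and uniformly in $\beta$,
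\[
\mathcal D_{L_0}(0,0,\theta)\ge\mathcal D_{L_0}(0,0,\theta)-\mathcal D_{L_0}(0,\mu_0,\theta)\ge c_0/2>L_0^{-1/7}.
\]
So $m\ne0$. For $r=L_k$ and every $H$, \eqref{eq:LP} and convexity give
\[
p(H)\ge p_r(H+j_rm)-j_rm^2/2\ge p(0)-\mathcal D_r(0,m,\theta)+Hp_r'(j_rm).
\]
By \eqref{eq:slope}, $p_r'(j_rm)\to m$ as $k\to\infty$. Thus $m$ is a nonzero subgradient at $0$ of the even function $p$. By \eqref{eq:onesided}, $\mu^+\ne\mu^-$ almost surely.
\end{proof}

\subsection{Bernoulli fields}

\begin{proof}[Proof of Theorem \ref{thm:bern}]
Now $g(K)=\sinh(2\beta K)/(\cosh2\beta K+\cosh2\beta\eps)$. With $z=\tanh^2(\beta\eps)$,
\[
V_\CW''(0)=\frac1{\beta(1-z)}-1,\qquad V_\CW''''(0)=\frac{2(1-3z)}{\beta(1-z)^3}.
\]
Both vanish at the point $\theta_\CW$ given by $\beta=3/2$, $z=1/3$, $\eps>0$, and their Jacobian is invertible there. At this point
\[
g(K)=\frac{\sinh3K}{\cosh3K+2}=K-\frac9{20}K^5+O(K^7).
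\]
Comparison of Taylor coefficients gives $3\sinh x<x(2+\cosh x)$ for $x>0$, so $g(K)<K$ for $K>0$. Hence, at $\theta_\CW$, the point $0$ is the only minimizer of $V_\CW$, and $V_\CW^{(6)}(0)>0$.

Apply Theorem \ref{thm:landau} with $R=2$, $n=6$ and small $\kappa$. By the inverse function theorem, $(\tau,w)=(V''(0),V''''(0))$ are $C^1$ coordinates near $\theta_\CW$, and they vanish at a nearby point $\theta_t$. Moreover, there is $m_0>0$ such that, for $\theta$ near $\theta_t$ and $H$ near $0$, all maximizers in \eqref{eq:landau} lie in $(-m_0,m_0)$, and $V^{(6)}$ lies between two positive constants on this interval.

Put $\Phi(x)=V(\sqrt x)$. Since $V$ is even, $\Phi'(x)=\frac12\int_0^1V''(t\sqrt x)\,dt$. Iterating this formula shows that $\Phi$ is $C^3$ on $[0,m_0^2)$, with
\[
\Phi'(0)=\tau/2,\qquad\Phi''(0)=w/12,\qquad c\le\Phi'''\le C .
\]
If $w\ge0$, $\Phi$ is strictly convex. Its minimizer $x=(m^*)^2$ is positive exactly when $\tau<0$, and then $|\tau|\asymp wx+x^2$. At $\theta_t$, $V'(m)\asymp m^5$ for small $m>0$. This proves (i) and (ii).

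If $w<0$, a positive minimizer satisfies $\Phi''(x)\ge0$, so $x\ge c|w|$. For $\tau\le0$, the point $0$ is not a minimizer. For $\tau\ge Cw^2$ it is the only one, because $\Phi(x)-\Phi(0)\ge\tau x/2+wx^2/24+cx^3/6$. On a small enough square in the coordinates $(\tau,w)$, this proves (iii).
\end{proof}

\section{Concluding Remarks}

For $\alpha$ close to $d$, Theorem \ref{thm:landau} reduces the thermodynamics of the long-range RFIM to the study of a function of one order parameter. Any feature of the Curie--Weiss phase diagram in a compact region of positive temperatures that is stable under $C^n$ perturbations therefore occurs on $\Z^d$. Theorems \ref{thm:gauss} and \ref{thm:bern} show in particular that the order of the transition depends on the law of the field.

The admissible size of $\alpha-d$ is not explicit, and we do not reach the predicted threshold $\alpha=4d/3$. The induction loses powers of the susceptibility, which is affordable only for small $\alpha-d$. Theorem \ref{thm:landau} is also not uniform as the temperature tends to zero, so the critical point of the ground state is not covered. Finally, our results concern thermodynamic quantities. The spatial decay of correlations, a question raised in \cite{ABM}, is not settled here.

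\end{document}
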